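\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Blow-up rate for beam and plate equations]
{The blow-up rate for the semilinear beam and plate equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy solutions of
$\partial_t^2u+\mu\partial_tu+\Delta^2u+mu=|u|^{p-1}u$
on $\R^n$ or on a torus which blow up at a finite time $T$.
In one dimension we prove, for every $p>1$, that all of them blow up at the rate
$(T-t)^{-2/(p-1)}$ of the associated ordinary differential equation.
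The constant in the asymptotic upper bound does not depend on the solution.
The same holds for $n=2$, $1<p\le4$ and for $n=3$, $3/2<p<15/7$.
No symmetry or sign condition is imposed.
Finite speed of propagation, on which the corresponding results for the wave equation rest,
is replaced by the almost conservation of the energy in large parabolic balls.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Blow-up Problem}
This paper determines how fast singularities form in the Cauchy problem
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t^2u+\mu\partial_tu+\Delta^2u+mu=|u|^{p-1}u,&(t,x)\in[0,T)\times\Omega,\\
(u,\partial_tu)(0)=(u_0,u_1)\in H^2(\Omega)\times L^2(\Omega).
\end{cases}
\end{equation}
Here $u$ is real valued, $p>1$, $\mu,m\in\R$, and $\Omega$ is $\R^n$ or a flat torus of dimension $n\le3$.
The equation is called the beam equation when $n=1$ and the plate equation when $n=2$.
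It is also known as the Petrovsky equation.

The concavity method of Levine \cite{Le} shows that many solutions have a finite lifespan,
for instance those of negative energy when $\mu=0$ and $m\ge0$.
Blow-up criteria and lifespan bounds for damped versions of the equation are given in \cite{Me,WT,HL}.
The next question is the rate. The equation $U''=U^p$ has a solution $c_p(T-t)^{-2/(p-1)}$,
and one asks whether every solution of \eqref{eq:main} with $T<\infty$ satisfies
\begin{equation}\label{eq:typeI}
\|u(t)\|_{L^\infty}\le C(T-t)^{-\frac2{p-1}}.
\end{equation}

For second order equations this question has a well developed theory.
The ODE rate for the Sobolev subcritical heat equation is due to Giga and Kohn \cite{GK}
and to Giga, Matsui and Sasayama \cite{GMS}.
For $\partial_t^2u-\Delta u=|u|^{p-1}u$ with $1<p\le1+4/(n-1)$,
Merle and Zaag \cite{MZ03,MZ05} proved it for local energy norms,
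using the Lyapunov functional of Antonini and Merle \cite{AM}.
See \cite{KSV,Ka} for larger powers.
These proofs use a monotone weighted energy in similarity variables.
For the wave equation this energy is supported in a backward light cone.

The picture is different for dispersive equations with infinite speed of propagation.
The upper bounds of Merle, Rapha\"el and Szeftel \cite{MRS} for the Schr\"odinger equation,
and of Boulenger and Lenzmann \cite{BL} for its biharmonic version, concern radial solutions
and do not have the scale invariant order.
The ring solutions of \cite{MRS} do blow up faster than scaling predicts.
See \cite{KK} for a recent bound in the mass critical case.

Since $\partial_t^2+\Delta^2=(\partial_t+i\Delta)(\partial_t-i\Delta)$,
the equation \eqref{eq:main} has the dispersion of the Schr\"odinger equation and has no light cones.
The concavity method controls only integrals over all of $\Omega$,
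so it does not prevent energy produced far away from focusing at one point.
To our knowledge, \eqref{eq:typeI} was not known for general solutions for any pair $(n,p)$.
We prove it for all $p>1$ when $n=1$, and for a range of powers when $n=2,3$
which includes the cubic plate equation.

\subsection{Method}
Rescale so that the time left before blow-up is one, and consider balls of a large radius $R$.
We propagate the statement that each such ball carries, on average in time, an energy at most $R^{n+\delta}$.
Under this hypothesis little energy reaches the frequencies above $R^{1-\delta}$,
and the lower frequencies are too slow to cross the ball.
Hence the energy of the ball is almost conserved.
As the equation is energy subcritical, the energy inherited from earlier times is small in the present units.
The virial identity then improves the hypothesis, because its error terms are of lower order than $R^{n+\delta}$.

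Several ingredients come from earlier work.
Time averaged bounds were derived from the energy and the virial identity in \cite{Le,Ca,AM,MZ03},
and the passage to fixed times through $\int|u|^{(p+3)/2}dx$ is as in \cite{MZ03}.
Local energies on balls whose radius is adapted to the relevant speeds were used for
infinite particle systems in \cite{FD}, and for dispersive equations with bounded data in \cite{DSS,Zh}.
Our high frequency estimate is a frequency envelope argument in the sense of \cite{Ta}.

\subsection{Notation and basic notions}
We set
\[
f(u):=|u|^{p-1}u,\qquad \alpha:=\frac2{p-1},\qquad \beta:=4\alpha+4-n,\qquad I:=[-4,-1],
\]
\[
Du:=(\partial_tu,\Delta u),\qquad \cE(u):=|Du|^2+|u|^{p+1}.
\]
Unless otherwise stated, $C$ depends only on $n$, $p$ and the exponents in the estimate at hand.
Other dependence is shown by a subscript.
Functions on a torus are regarded as periodic functions on $\R^n$,
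and $B(y,R)$ is the ball in $\R^n$ with center $y$ and radius $R$.

Fix a radial $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$.
For dyadic $N$ let $P_{\le N}$ be the Fourier multiplier with symbol $\chi(\xi/N)$, and put
$P_N:=P_{\le N}-P_{\le N/2}$ and $P_{>N}:=1-P_{\le N}$.
Sums over $M$ or $N$ are dyadic.

For $R\ge1$, $1\le q\le\infty$ and an interval $I'$, we use the uniformly local norms
\[
\|h\|_{X^q(I')}:=\sup_{y\in\R^n}\|h\|_{L^q(I';L^2(B(y,R)))},\qquad X^q:=X^q(I).
\]
Their dependence on $R$ is not displayed.
Multiplying $R$ by a fixed constant gives an equivalent norm.
By translation invariance, convolution in $x$ with a kernel $k$ has norm at most $\|k\|_{L^1}$ on $X^q(I')$.
We also fix $\zeta\in C_c^\infty(B(0,3))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,2)$, and write
$\zeta_y(x):=\zeta((x-y)/R)$.

By a solution we mean a mild solution for which $(u,\partial_tu)$ is continuous in $H^2(\Omega)\times L^2(\Omega)$.
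Since $H^2\subset L^\infty$, the map $f:H^2\to L^2$ is Lipschitz on bounded sets.
Thus \eqref{eq:main} has a unique maximal solution, and its norm in $H^2\times L^2$
is unbounded if the maximal time $T$ is finite.

\section{Main Results}
Throughout the paper we assume that one of the following holds:
\begin{equation}\label{eq:range}
n=1,\ 1<p<\infty;\qquad n=2,\ 1<p\le4;\qquad n=3,\ \frac32<p<\frac{15}7.
\end{equation}
In all these cases $\beta>2$ and $n/2<\min(2,p)$.

\subsection{Upper bound}
The first theorem bounds the amplitude and the local energy at the scale invariant rates.

\begin{Theorem}[Upper bound for the blow-up rate]\label{thm:upper}
Assume \eqref{eq:range}. There is a constant $C_*=C_*(n,p)$ such that every maximal solution of
\eqref{eq:main} with $T<\infty$ satisfies
\begin{gather}
\limsup_{t\uparrow T}\ (T-t)^{\frac2{p-1}}\|u(t)\|_{L^\infty}\le C_*,\label{eq:up1}\\
\limsup_{t\uparrow T}\ (T-t)^{\frac{2(p+1)}{p-1}-\frac n2}
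\sup_{y}\int_{B(y,\sqrt{T-t})}\big(|\partial_tu|^2+|\Delta u|^2\big)(t,x)\,dx\le C_*.\label{eq:up2}
\end{gather}
\end{Theorem}

\begin{Remark}
The theorem settles the question completely in one dimension.
For $n=2,3$, the restrictions on $p$ come from the proof, mainly from Lemma \ref{lem:exp}.
We do not claim that they are necessary, and the other powers remain open.
\end{Remark}

\subsection{Lower bound}
The second theorem shows that the exponent in \eqref{eq:up1} is attained by every blow-up solution.

\begin{Theorem}[Lower bound for the blow-up rate]\label{thm:lower}
Under the assumptions of Theorem \ref{thm:upper},
\[
\liminf_{t\uparrow T}\ (T-t)^{\frac2{p-1}}\max_{0\le t'\le t}\|u(t')\|_{L^\infty}>0.
\]
\end{Theorem}

\begin{Remark}
By odd reflection, both theorems also hold on an interval or a rectangular box with the hinged boundary
conditions $u=\Delta u=0$, for data in $(H^2\cap H^1_0)\times L^2$.
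\end{Remark}

\section{Fundamental estimates on uniformly local spaces}
The constants in this section are independent of $R\ge1$, $y\in\R^n$ and $N\ge1$.
We begin with two consequences of interior elliptic regularity.

\begin{Lemma}\label{lem:loc}
Let $1\le q\le\infty$. Then
\begin{align}
\|\zeta_yh\|_{L^q(I;H^2)}&\le C\big(\|h\|_{X^q}+\|\Delta h\|_{X^q}\big),\label{eq:loc1}\\
\|\zeta_yP_{\le N}h\|_{L^q(I;H^s)}&\le CN^{s-2}\big(\|h\|_{X^q}+\|\Delta h\|_{X^q}\big)&&(s\ge2),\label{eq:loc2}\\
\|\zeta_yP_Nh\|_{L^q(I;H^s)}&\le CN^{s-2}\|P_N\Delta h\|_{X^q}&&(s\ge0).\label{eq:loc3}
\end{align}
\end{Lemma}

\begin{proof}
The interior estimate
\begin{equation}\label{eq:ell}
\|h\|_{H^2(B(y,3R))}\le C\|h\|_{L^2(B(y,4R))}+C\|\Delta h\|_{L^2(B(y,4R))}
\end{equation}
holds uniformly in $R\ge1$ and gives \eqref{eq:loc1}.
The kernels of $\nabla^lP_{\le N}$ and of $\nabla^l\Delta^{-1}(P_{\le2N}-P_{\le N/4})$
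have $L^1$ norms $CN^l$ and $CN^{l-2}$, respectively.
For integer $s$, the first fact and \eqref{eq:ell} give \eqref{eq:loc2}, and the second gives \eqref{eq:loc3}.
The other values of $s$ follow by interpolation.
\end{proof}

\begin{Lemma}\label{lem:sob}
For $h\in H^2_{\rm loc}(\R^n)$ and $x\in\R^n$,
\[
|h(x)|^{p-1}\le C\Gamma^{4/\beta},\qquad\text{where}\quad
\Gamma:=1+\int_{B(x,1)}\big(|\Delta h|^2+|h|^{p+1}\big).
\]
\end{Lemma}

\begin{proof}
Elliptic regularity, the Sobolev embedding and scaling give, for $0<\ell\le1$,
\[
|h(x)|\le C\ell^{2-\frac n2}\Gamma^{\frac12}+C\ell^{-\frac n{p+1}}\Gamma^{\frac1{p+1}}.
\]
For $\ell=\Gamma^{-1/\beta}$ both terms equal $C\Gamma^{2\alpha/\beta}$.
\end{proof}

Next we recall the fractional chain rule for powers.

\begin{Lemma}[{\cite[Section 5.4.3]{RS}}]\label{lem:chain}
If $n/2<s<p$, then every real valued $U\in H^s(\R^n)$ satisfies
$\|f(U)\|_{H^s}\le C\|U\|_{L^\infty}^{p-1}\|U\|_{H^s}$.
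\end{Lemma}

We shall need non-integer $s$ close to $p$.
Related Besov estimates are in \cite{GOV} for $s<\min(2,p)$ and in \cite{FIW} for all $s<p$.
In \cite{FIW}, as below, a time dependent dilation reduces such estimates to a single scale.

To localize the chain rule in frequency and in space, we define
\[
\|h\|_{[N]}:=\big\|\min\{1,N^{-s}(1+|\xi|^2)^{s/2}\}\,\hat h\big\|_{L^2},
\]
with the unitary Fourier transform. Clearly
\begin{equation}\label{eq:Nnorm}
C^{-1}\|P_Nh\|_{L^2}\le\|h\|_{[N]}\le\min\big(\|h\|_{L^2},N^{-s}\|h\|_{H^s}\big).
\end{equation}

\begin{Lemma}\label{lem:nonlin}
Let $n/2<s<p$, $1\le\rho\le2$ and $l\ge1$. For bounded real valued $u$ on $I\times\R^n$,
\[
\|P_Nf(u)\|_{X^\rho}\le C\sup_y\Big\|\|\zeta_yu\|_{L^\infty_x}^{p-1}\|\zeta_yu\|_{[N]}\Big\|_{L^\rho(I)}
+C_l(NR)^{-l}\|f(u)\|_{X^\rho}.
\]
The same estimate holds with $f(u)$ replaced by $u$ and the factor $\|\zeta_yu\|_{L^\infty_x}^{p-1}$ omitted.
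\end{Lemma}

\begin{proof}
Let $U=\zeta_yu(t)$ and $U_1=P_{\le N}U$. Then $\|U_1\|_{L^\infty}\le C\|U\|_{L^\infty}$.
By Lemma \ref{lem:chain},
\begin{align*}
\|P_Nf(U)\|_{L^2}&\le C\|f(U)-f(U_1)\|_{L^2}+CN^{-s}\|f(U_1)\|_{H^s}\\
&\le C\|U\|_{L^\infty}^{p-1}\big(\|U-U_1\|_{L^2}+N^{-s}\|U_1\|_{H^s}\big)
\le C\|U\|_{L^\infty}^{p-1}\|U\|_{[N]}.
\end{align*}
The difference $f(u)-f(U)$ is bounded by $|f(u)|$ and vanishes on $B(y,2R)$.
On $B(y,R)$ it therefore meets only the part of the kernel of $P_N$ outside $B(0,R)$,
whose $L^1$ norm is at most $C_l(NR)^{-l}$.
The linear version follows in the same way from \eqref{eq:Nnorm}.
\end{proof}

\section{Estimates for the Duhamel term}
\subsection{Definition of admissible solutions}
In Section \ref{sec:proofs} we reduce \eqref{eq:main} to
\begin{equation}\label{eq:red}
\partial_t^2u+\Delta^2u=g,\qquad g:=a(t)f(u)+bu,
\end{equation}
where $a\in C^1$ and $b\in\R$. For $j\in\mathbb Z$ we write from now on
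\[
u_j(t,x):=4^{j\alpha}u(4^jt,2^jx).
\]
This function solves \eqref{eq:red} with the coefficients $a(4^jt)$ and $16^jb$,
and we denote its right hand side by $g_j$. We have
\begin{equation}\label{eq:scale}
\int_{B(y,r)}|Du_j(t)|^2dx=2^{j\beta}\int_{B(2^jy,2^jr)}|Du(4^jt)|^2dx,
\end{equation}
and $|u|^{p+1}$ scales in the same way.

Let $\delta=\delta(n,p)\in(0,1)$ be the number fixed in Lemma \ref{lem:exp} below. For $R\ge1$ put
\[
E:=R^{n+\delta},\qquad \nu:=E^{\frac1{\beta-2}},
\]
\[
\Phi_R(u):=\max\Big\{\frac1E\sup_y\int_I\int_{B(y,R)}\cE(u)\,dx\,dt,\ \
\frac{\|u\|_{L^\infty(I\times\R^n)}^{p-1}}{\nu^4},\ \
\frac{\|Du\|_{X^\infty}^2}{\nu^\beta}\Big\}.
\]

\begin{Definition}\label{def:adm}
Let $J\ge2$ be an integer and let $u$ solve \eqref{eq:red} for $-4^J\le t\le-1/4$, on $\R^n$ or on any flat torus.
Let $z$ be the solution of $\partial_t^2z+\Delta^2z=0$ with the same data as $u$ at $t=-4^J$,
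and define $z_j$ in the same way as $u_j$. We call $u$ \emph{$(R,J)$-admissible} if
\begin{enumerate}
\item[(a)] $1/2\le a\le2$, $|a'|\le4^{-J}$ and $|b|\le16^{-J}$;
\item[(b)] $\Phi_R(u_j)\le1$ for $-1\le j<J$;
\item[(c)] $\|Dz_j\|_{X^\infty}\le(2+j)R^{n/2}$ for $-1\le j<J$.
\end{enumerate}
\end{Definition}

For such $u$, for $-1\le j<J$, and for an exponent $\rho\in[1,2]$ to be chosen, we set
\[
W_j(N):=\|P_ND(u_j-z_j)\|_{X^\infty},\quad G_j(N):=\|P_Ng_j\|_{X^\rho},\quad
\omega(N):=\Big(1+\frac NR\Big)^{\frac n\rho}.
\]

\subsection{Propagation of a single frequency}
Waves of frequency $N$ travel a distance of order $N$ in unit time.
The factor $\omega(N)$ accounts for the balls from which they can arrive.

\begin{Lemma}\label{lem:lin}
For $N\ge1$, $t\in[-4,0]$ and every interval $I'\subset I$,
\[
\sup_y\Big\|\int_{I'}e^{i(t-t')\Delta}P_Nh(t')\,dt'\Big\|_{L^2(B(y,R))}\le C\omega(N)\|P_Nh\|_{X^\rho}.
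\]
\end{Lemma}

\begin{proof}
Put $\tilde h=P_Nh$, so that $\tilde h=P_{\le2N}\tilde h$.
A ball of radius $r\ge R$ is covered by at most $C(r/R)^n$ balls $B_i$ of radius $R$. Since $\rho\le2$,
\begin{equation}\label{eq:cover}
\|\tilde h\|_{L^1(I;L^2(B(y,r)))}
\le C\Big(\sum_i\int_I\|\tilde h\|_{L^2(B_i)}^\rho dt'\Big)^{\frac1\rho}
\le C\Big(\frac rR\Big)^{\frac n\rho}\|\tilde h\|_{X^\rho}.
\end{equation}
Let $r_0=2R+64N$. The part of $\tilde h$ in $B(y,r_0)$ is estimated by \eqref{eq:cover}
and the $L^2$ boundedness of $e^{i(t-t')\Delta}P_{\le2N}$.

For $|t-t'|\le4$ and $|x|\ge64N$, the phase $x\cdot\xi-(t-t')|\xi|^2$ has gradient at least $|x|/2$ on $|\xi|\le4N$.
Integration by parts bounds the kernel of $e^{i(t-t')\Delta}P_{\le2N}$ at such $x$ by $CN^n(N|x|)^{-2n-1}$.
For $l\ge0$, the annulus $2^lr_0\le|x-y|<2^{l+1}r_0$ is at distance at least $\max(64N,2^{l-1}r_0)$ from $B(y,R)$.
By Young's inequality and \eqref{eq:cover}, it contributes at most
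$C2^{-l(n+1)}2^{ln/\rho}\omega(N)\|\tilde h\|_{X^\rho}$. This is summable in $l$.
\end{proof}

\begin{Lemma}[Estimate across the scales]\label{lem:duh}
If $u$ is $(R,J)$-admissible, $-1\le j<J$ and $N\ge1$, then
\[
W_j(N)\le C\sum_{l=0}^{J-1-j}2^{-l\beta/2}\,\omega(2^lN)\,G_{j+l}(2^lN).
\]
\end{Lemma}

\begin{proof}
For $t\in I$, Duhamel's formula reads
\[
(\partial_t+i\Delta)P_N(u_j-z_j)(t)=\int_{-4^{J-j}}^te^{i(t-t')\Delta}P_Ng_j(t')\,dt'.
\]
Split the integral into the parts where $t'\in4^lI$, and pass in the $l$-th part to the variables of $u_{j+l}$.
The source becomes $P_{2^lN}g_{j+l}$ on a subinterval of $I$.
The time of observation becomes $4^{-l}t\in[-4,0]$, and the radius becomes $2^{-l}R\le R$.
By \eqref{eq:scale} the norm is multiplied by $2^{-l\beta/2}$. Now apply Lemma \ref{lem:lin}.
\end{proof}

\section{Estimates for the nonlinearity}
We now show that the high frequencies of an admissible solution are small.
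For $1\le q\le\infty$ and $1\le\rho\le2$, let
\[
\sigma(q):=4-2\min\Big(\frac1q,\frac4\beta\Big),\qquad \frac1{\rho^*}:=\frac1\rho-\frac12.
\]
We divide \eqref{eq:range} into two cases:
\begin{align*}
&\text{Case A:}\quad n=1,\ p<9;\qquad n=2,\ p<3;\qquad n=3.\\
&\text{Case B:}\quad n=1,\ p\ge9;\qquad n=2,\ 3\le p\le4.
\end{align*}
Let $K$ be the largest dyadic number not exceeding $R^{1-\delta}$.
In Case B, let $N_0$ be the largest dyadic number not exceeding $R^\kappa$, with $\kappa$ chosen below. Define
\[
\eta(N):=
\begin{cases}
E^{1/2}\nu^4N^{-s}&\text{in Case A},\\[3pt]
E^{1/2}\big(\nu^{\sigma(\rho^*)}N_0^{s-2}N^{-s}+\nu^{\sigma(\rho)}N^{-2}\big)&\text{in Case B}.
\end{cases}
\]
The following elementary lemma is proved in Appendix \ref{app}.

\begin{Lemma}\label{lem:exp}
One can choose $\delta\in(0,1)$, $\rho\in(1,2]$, $s\in(n/2,p)$ and, in Case B, $\kappa\in(0,1-\delta)$,
depending only on $n$ and $p$, so that
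\[
\frac n\rho<\min(s,2),\qquad \eta(K)\le CR^{n/2}\quad(R\ge1).
\]
Moreover, $\rho=2$ and $s<2$ in Case A, while $s>2$ and $\nu^{\sigma(\rho)}N_0^{-2}\le CR^{-\delta}$ in Case B.
\end{Lemma}

\begin{Proposition}[Smallness of the high frequencies]\label{prop:high}
There is $R_1=R_1(n,p)$ with the following property.
Let $R\ge R_1$, let $u$ be $(R,J)$-admissible, let $1\le k<J$, and put $I_k:=[-4^{k+1},-1/4]$. Then
\[
\|DP_{>K}u\|_{X^\infty(I_k)}+\|P_{>K}g\|_{X^1(I_k)}\le C_kR^{n/2}.
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: the amplitude.}
Fix $j$ and $y$, and put
\[
A(t):=1+\|\zeta_yu_j(t)\|_{L^\infty}^{p-1},\qquad \Gamma(t):=1+\int_{B(y,4R)}\cE(u_j)(t)\,dx.
\]
By (b) and Lemma \ref{lem:sob}, we have $A\le C\min(\nu^4,\Gamma^{4/\beta})$ on $I$ and
$\int_I\Gamma\,dt\le CE=C\nu^{\beta-2}$.
For $\beta/4\le q<\infty$ it follows that
\[
\int_IA^q\,dt\le C\nu^{4q-\beta}\int_I\Gamma\,dt\le C\nu^{4q-2}.
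\]
Using H\"older's inequality when $q<\beta/4$, we obtain
\begin{equation}\label{eq:A}
\|A\|_{L^q(I)}\le C\nu^{\sigma(q)}\qquad(1\le q\le\infty).
\end{equation}
Since $u_j^2\le1+|u_j|^{p+1}$, conditions (a) and (b) also give
\begin{equation}\label{eq:H2}
\|u_j\|_{X^2}+\|\Delta u_j\|_{X^2}\le CE^{1/2},\qquad
\|f(u_j)\|_{X^\rho}+\|u_j\|_{X^\rho}\le C\nu^4E^{1/2}.
\end{equation}
As $\nu$ is a fixed power of $R$, Lemma \ref{lem:nonlin} with large $l$ yields
\begin{equation}\label{eq:G0}
G_j(N)\le C\sup_y\big\|A\,\|\zeta_yu_j\|_{[N]}\big\|_{L^\rho(I)}+CE^{1/2}N^{-2}.
\end{equation}

\emph{Step 2: the frequency envelope.}
We claim that, for large $R$,
\begin{equation}\label{eq:env}
G_j(N)\le C(2+j)\eta(N),\qquad W_j(N)\le C(2+j)\omega(N)\eta(N)\qquad(N\ge K).
\end{equation}
The function $\omega\eta$ is nonincreasing because $n/\rho<\min(s,2)$, and $2+j+l\le(2+j)(1+l)$.
Hence Lemma \ref{lem:duh} gives the following implication, for any $N_1\ge1$.
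If $G_j(N)\le S(2+j)\eta(N)$ for all $j$ and all $N\ge N_1$, then
\begin{equation}\label{eq:imp}
W_j(N)\le CS(2+j)\omega(N)\eta(N)\qquad(-1\le j<J,\ N\ge N_1).
\end{equation}
So it suffices to estimate $G_j$.

In Case A, we have $\|\zeta_yu_j\|_{[N]}\le N^{-s}\|\zeta_yu_j\|_{H^2}$.
Then \eqref{eq:loc1} and \eqref{eq:A}--\eqref{eq:G0} give $G_j(N)\le C\eta(N)$ for all $N\ge1$.

In Case B, write $u_j=P_{\le N_0}u_j+\sum_{M>N_0}P_Mu_j$.
By \eqref{eq:Nnorm}, \eqref{eq:loc2}, \eqref{eq:loc3}, \eqref{eq:H2} and (c),
\begin{align*}
\big\|\|\zeta_yP_{\le N_0}u_j\|_{[N]}\big\|_{L^2(I)}&\le CE^{1/2}N_0^{s-2}N^{-s},\\
\big\|\|\zeta_yP_Mu_j\|_{[N]}\big\|_{L^\infty(I)}
&\le C\min\Big(1,\frac{M^s}{N^s}\Big)M^{-2}\big(W_j(M)+(2+j)E^{1/2}\big).
\end{align*}
Insert these bounds into \eqref{eq:G0}, and use \eqref{eq:A} with $q=\rho^*$ and $q=\rho$, respectively.
Since $s>2$, we have $\sum_M\min(1,M^s/N^s)M^{-2}\le CN^{-2}$. Therefore
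\begin{equation}\label{eq:G1}
G_j(N)\le C(2+j)\eta(N)+C\nu^{\sigma(\rho)}\sum_{M>N_0}\min\Big(1,\frac{M^s}{N^s}\Big)M^{-2}W_j(M).
\end{equation}
Let
\[
S:=\sup_{-1\le j<J}\ \sup_{N>N_0}\frac{G_j(N)}{(2+j)\eta(N)}.
\]
Each $W_j(M)$ is bounded in $M$, so $G_j(N)=O(N^{-2})$ by \eqref{eq:G1}. Thus $S$ is finite.
Since $\eta(M)$ is nonincreasing and $M^s\eta(M)$ is nondecreasing,
\[
\min(1,M^s/N^s)\,\eta(M)\le\eta(N).
\]
Also $\sum_{M>N_0}M^{-2}\omega(M)\le CN_0^{-2}$, because $N_0\le R$ and $n/\rho<2$.
Now \eqref{eq:imp}, \eqref{eq:G1} and Lemma \ref{lem:exp} give
\[
S\le C+C\nu^{\sigma(\rho)}N_0^{-2}S\le C+CR^{-\delta}S.
\]
For large $R$ we get $S\le C$ and $K>N_0$. This proves \eqref{eq:env}.

\emph{Step 3: summation.}
Since $K\le R$ and $n/\rho<\min(s,2)$, we deduce from \eqref{eq:env} that
\[
\sum_{N\ge K}\big(W_j(N)+G_j(N)\big)\le C(2+j)\eta(K)\le C(2+j)R^{n/2}.
\]
The interval $I_k$ is the union of the $4^jI$ with $-1\le j\le k$.
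In the variables of $u_j$, the operator $P_{>K}$ becomes $P_{>2^jK}=\sum_{N\ge2^{j+1}K}P_N$,
which involves only $N\ge K$. The free part $DP_{>2^jK}z_j$ is bounded by (c).
Scaling back gives the assertion.
\end{proof}

\section{Estimates for the localized energy}
For $y\in\R^n$ we define
\[
H_y(t):=\int\zeta_y\Big(\frac12|Du|^2-\frac{a(t)}{p+1}|u|^{p+1}\Big)dx.
\]

\begin{Lemma}[Almost conservation]\label{lem:energy}
Under the assumptions of Proposition \ref{prop:high},
\[
H_y(t)\le\big(C2^{-k\beta}+C_k(4^{-J}+R^{-\delta})\big)E\qquad(t\in I_k,\ y\in\R^n),
\]
where $C$ is independent of $k$.
\end{Lemma}

\begin{proof}
By (b) and \eqref{eq:scale},
\begin{equation}\label{eq:past}
\int_{4^jI}\int_{B(y,4R)}\cE(u)\,dx\,dt\le C2^{j(2-\beta)}E\qquad(-1\le j<J).
\end{equation}
In particular $\|Du\|_{X^2(I_k)}^2+\|u\|_{X^2(I_k)}^2\le C_kE$.
The interval $4^kI$ has length $3\cdot4^k$, so it contains a time $t_*$ with $H_y(t_*)\le C2^{-k\beta}E$.
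It remains to bound the oscillation of $H_y$ on $I_k$.

Write $\phi=\zeta_y$, $v=P_{\le K}u$ and $h=P_{>K}u$, and put
\[
\widetilde H:=H_y-\frac12\int\phi|Dh|^2dx
=\int\phi\Big(\frac12|Dv|^2+Dv\cdot Dh-\frac a{p+1}|u|^{p+1}\Big)dx.
\]
Proposition \ref{prop:high} gives $|H_y-\widetilde H|\le C_kR^n=C_kR^{-\delta}E$.
The functions $v$ and $h$ solve the linear equation with sources $P_{\le K}g$ and $P_{>K}g$.
Let $\mathcal C:=2\nabla\phi\cdot\nabla+(\Delta\phi)$ be the commutator of $\Delta$ and $\phi$.
This operator is skew-symmetric, and integration by parts gives
\begin{align*}
\frac{d\widetilde H}{dt}
={}&\int\phi\Big(bu\,\partial_tu-\frac{a'}{p+1}|u|^{p+1}\Big)dx-\int\phi\,(P_{>K}g)\,\partial_th\,dx\\
&-\int\Delta u\;\mathcal C\partial_tv\,dx+\int\partial_th\;\mathcal C\Delta v\,dx.
\end{align*}
Here $\mathcal C$ acts only on the smooth function $Dv$.
To justify the integrated identity, one replaces $h$ by $P_{\le N}h$ in the quadratic terms and lets $N\to\infty$.

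We integrate the absolute values of the four terms over $I_k$.
The first contributes at most $C_k4^{-J}E$, by (a) and \eqref{eq:past}.
The second contributes at most $C_kR^n$, by Proposition \ref{prop:high}.
Next, $|\nabla\phi|+|\Delta\phi|\le C/R$ and
\[
\|\nabla Dv\|_{X^2(I_k)}\le CK\|Du\|_{X^2(I_k)},\qquad
\|Dv\|_{X^2(I_k)}+\|Dh\|_{X^2(I_k)}\le C\|Du\|_{X^2(I_k)}.
\]
So the last two terms contribute at most $C_k(K/R)E\le C_kR^{-\delta}E$.
\end{proof}

Combining this with the virial identity, we improve condition (b) at the unit scale.

\begin{Proposition}[Improvement of the bound]\label{prop:key}
There are $R_0$ and $J_0$, depending only on $n$ and $p$, such that every $(R,J)$-admissible solution
with $R\ge R_0$ and $J\ge J_0$ satisfies $\Phi_R(u)\le1/2$.
\end{Proposition}

\begin{proof}
Let $R\ge R_1$ and $1\le k<J$. With $C_k\ge1$ from Lemma \ref{lem:energy}, set
\[
\varepsilon:=2^{-k\beta}+C_k\Big(4^{-J}+R^{-\delta\frac{p-1}{p+1}}\Big).
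\]
Then $H_y\le C\varepsilon E$ on $I_k$, and $\varepsilon E\ge R^n\ge1$.
The constants $C$ below are independent of $k$.

Fix $\psi\in C_c^\infty((-16,-1/4))$ with $\psi\ge0$ and $\psi=1$ on $I$, and let $\Psi(t,x)=\psi(t)\zeta_y(x)$.
Testing \eqref{eq:red} with $\Psi u$ gives
\begin{multline}\label{eq:virial}
\iint\Psi\big(|\partial_tu|^2-|\Delta u|^2+a|u|^{p+1}\big)\\
=\iint\Big(\frac12\partial_t^2\Psi-b\Psi\Big)u^2+\iint\Delta u\,(2\nabla\Psi\cdot\nabla u+u\Delta\Psi).
\end{multline}
By H\"older's inequality and \eqref{eq:past}, the first integral on the right is at most
\[
CE^{\frac2{p+1}}R^{n\frac{p-1}{p+1}}=CR^{-\delta\frac{p-1}{p+1}}E.
\]
By \eqref{eq:ell} and \eqref{eq:past}, the second is at most $CE/R$.
Adding $\frac{p+3}2\int\psi H_y\,dt$ to \eqref{eq:virial}, we find
\[
\iint\Psi\Big(\frac{p+7}4|\partial_tu|^2+\frac{p-1}4|\Delta u|^2+\frac{p-1}{2(p+1)}\,a|u|^{p+1}\Big)\le C\varepsilon E.
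\]
Since $y$ is arbitrary, this proves
\begin{equation}\label{eq:avg}
\sup_y\int_I\int_{B(y,3R)}\cE(u)\,dx\,dt\le C\varepsilon E.
\end{equation}

We pass to fixed times. We have $|u|^{(p+3)/2}\le1+\cE(u)$ and $\big|\partial_t|u|^{(p+3)/2}\big|\le C\cE(u)$.
So \eqref{eq:avg} implies $\int_{B(y,3R)}|u(t)|^{(p+3)/2}dx\le C\varepsilon E$ for all $t\in I$.
By (b), $|u|^{(p-1)/2}\le\nu^2$ on $I$. Therefore
\[
\int_{B(y,3R)}|u(t)|^{p+1}dx\le C\varepsilon E\nu^2=C\varepsilon\nu^\beta.
\]
Together with the bound for $H_y$, and then Lemma \ref{lem:sob}, this gives
\begin{equation}\label{eq:ptw}
\sup_{t\in I}\sup_y\int_{B(y,R)}\cE(u)(t)\,dx\le C\varepsilon\nu^\beta,\qquad
\|u\|_{L^\infty(I\times\R^n)}^{p-1}\le C\varepsilon^{4/\beta}\nu^4.
\end{equation}
By \eqref{eq:avg} and \eqref{eq:ptw}, $\Phi_R(u)\le C(\varepsilon+\varepsilon^{4/\beta})$.
We first choose $k$ large, and then $J_0>k$ and $R_0\ge R_1$ large, so that this is at most $1/2$.
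\end{proof}

\section{Proofs of Theorems \ref{thm:upper} and \ref{thm:lower}}\label{sec:proofs}
For $t_0<T$, the function $e^{\mu t/2}u(t_0+t)$ solves \eqref{eq:red} with
$a(t)=e^{-(p-1)\mu t/2}$ and $b=\mu^2/4-m$.
We take $t_0$ close to $T$, and call the new function and its lifespan $u$ and $T$ again.
We may then assume that, on $[0,T)$,
\begin{equation}\label{eq:coef}
T\le1,\qquad \tfrac12\le a,\,e^{\mu t/2}\le2,\qquad T|a'|\le1,\qquad T^2|b|\le1.
\end{equation}
It suffices to prove both theorems for this function.
Indeed, by \eqref{eq:up1}, the extra term $\mu u/2$ in the time derivative does not contribute to \eqref{eq:up2}.

For $T/2\le T'\le T$ and $0<\tau\le T/8$, we define
\[
u^{T',\tau}(t,x):=\tau^\alpha u(T'+\tau t,\sqrt\tau\,x),\qquad \Phi_R(T',\tau):=\Phi_R(u^{T',\tau}).
\]
The last quantity involves only the times in $[T'-4\tau,T'-\tau]\subset[0,T)$.

\subsection{Proof of Theorem \ref{thm:upper}}
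We first restate Proposition \ref{prop:key} in the original variables.

\begin{Lemma}\label{lem:step}
For every $\tau_1\in(0,T/8]$ there is $\tau_2\in(0,\tau_1)$ such that the following holds for all
$R\ge R_0$ and $T'\in[T/2,T]$. If $\Phi_R(T',\tau)\le1$ for all $\tau\le\tau_1$, then
$\Phi_R(T',\tau)\le1/2$ for all $\tau\le\tau_2$.
\end{Lemma}

\begin{proof}
For small $\tau$, choose $J$ with $\tau_1<4^J\tau\le4\tau_1$.
We check that $u^{T',\tau}$ is $(R,J)$-admissible.
Condition (a) follows from \eqref{eq:coef} and $4^J\tau\le T$.
Condition (b) holds because $(u^{T',\tau})_j=u^{T',4^j\tau}$.

The initial time $T'-4^J\tau$ lies in $[0,T-\tau_1]$, where $\|Du\|_{L^2(\Omega)}$ is bounded.
This norm is conserved by the free flow.
In the periodic case, a ball of radius at most $R$ meets at most $C_\Omega R^n$ period cells.
Hence, in both cases, there is $C_1=C_1(u,\tau_1,\Omega)$ such that
\[
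\|Dz_j\|_{X^\infty}\le C_1(4^j\tau)^{\beta/4}R^{n/2}\le C_12^{j-J}R^{n/2}\le C_1\frac{2+j}{2+J}R^{n/2}
\qquad(-1\le j<J).
\]
We choose $\tau_2$ so small that $\tau\le\tau_2$ forces $J\ge\max(J_0,C_1)$.
Then (c) holds, and Proposition \ref{prop:key} applies.
\end{proof}

\emph{Step 1: a bound depending on the solution.}
Let $\tau_1=T/8$ and let $\tau_2$ be given by Lemma \ref{lem:step}.
The solution is bounded in $H^2\times L^2$ on $[0,T-\tau_2]$.
So, whenever $T'-\tau\le T-\tau_2$, we have $\Phi_R(T',\tau)\le C_u(R^{-\delta}+\nu^{-4})$.
Fix $R\ge R_0$ such that this is at most $1/2$.

The function $\Phi_R(T',\tau)$ is jointly continuous.
It tends to zero as $\tau\downarrow0$, locally uniformly for $T'<T$. Hence
\[
\Theta(T'):=\sup_{0<\tau\le\tau_1}\Phi_R(T',\tau)
\]
is continuous on $[T/2,T)$. By the choice of $R$, we have $\Theta(T/2)\le1/2$.
If $\Theta(T')\le1$, then $\Theta(T')\le1/2$: this follows from Lemma \ref{lem:step} for $\tau\le\tau_2$,
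and from the choice of $R$ for $\tau\ge\tau_2$.
Thus $\Theta\le1/2$ on $[T/2,T)$. Letting $T'\uparrow T$ with $\tau$ fixed, we obtain
\begin{equation}\label{eq:final}
\Phi_R(T,\tau)\le\frac12\qquad(0<\tau\le T/8).
\end{equation}

\emph{Step 2: the universal constant.}
Call $R\ge R_0$ good if $\Phi_R(T,\tau)\le1/2$ for all sufficiently small $\tau$.
By Step 1, a good $R$ exists.
Since $E$ and $\nu$ are fixed powers of $R$, there is $\lambda=\lambda(n,p)\in(0,1)$ such that
$\Phi_{R'}\le2\Phi_R$ whenever $\max(1,\lambda R)\le R'\le R$.
If $R$ is good, then Lemma \ref{lem:step} with a small $\tau_1$ shows that $\max(R_0,\lambda R)$ is good.
After finitely many steps we find that $R_0$ is good.
The last two entries of $\Phi_{R_0}(T,\tau)$, evaluated at the rescaled time $-1$,
now give \eqref{eq:up1} and \eqref{eq:up2}. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
Fix $R$ as in \eqref{eq:final}, $\tau_1=T/8$, $\rho=2$ and $s\in(n/2,\min(2,p))$.
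In this subsection constants may depend on $u$. For $\tau\le\tau_1$ put
\[
\mathcal M(\tau):=\|u^{T,\tau}\|_{L^\infty(I\times\R^n)},\qquad
Z(\tau):=\mathcal M(\tau)+\|\Delta u^{T,\tau}\|_{X^\infty}.
\]
The function $Z$ is continuous, and it is bounded by \eqref{eq:final}. We claim that, as $\tau\downarrow0$,
\begin{equation}\label{eq:Z}
Z(\tau)\le o(1)+C\sum_{l\ge0,\ 4^l\tau\le\tau_1}4^{-l\alpha}\mathcal M(4^l\tau)^{p-1}Z(4^l\tau).
\end{equation}
To see this, choose $J$ as in Lemma \ref{lem:step} and split Duhamel's formula for $u^{T,\tau}$
as in Lemma \ref{lem:duh}.
In the original variables the free solution is bounded in $H^2(\Omega)$, so it contributes $O(\tau^\alpha)$.
By Lemma \ref{lem:nonlin} and \eqref{eq:loc1}, the $l$-th source satisfies
\[
\|g_l\|_{X^2}+\sup_{N\ge2}N^s\|P_Ng_l\|_{X^2}\le C\big(\mathcal M(4^l\tau)^{p-1}+(4^l\tau)^2\big)Z(4^l\tau).
\]
For $N\ge2$ we use Lemma \ref{lem:lin}, noting that $\sum_NN^{n/2-s}<\infty$.
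For the low frequencies we use that the kernel of $P_{\le1}\sin(t\Delta)/\Delta$ is bounded in the Schwartz class for $|t|\le4$.
Thus, in the variables of the $l$-th scale, the $l$-th Duhamel term obeys the same bound in the
uniformly local $H^2$ norm, and hence in $L^\infty$.
Scaling back multiplies its $L^\infty$ norm by $4^{-l\alpha}$,
and the norm of its Laplacian by at most $2^{-l\beta/2}\le4^{-l\alpha}$.
The terms containing $(4^l\tau)^2$ add up to $o(1)$. This proves \eqref{eq:Z}.

Let $\overline Z(\tau):=\sup_{\tau\le\tau'\le\tau_1}(\tau/\tau')^{\alpha/(2p)}Z(\tau')$.
Then \eqref{eq:Z} implies
\begin{equation}\label{eq:Zbar}
Z(\tau)\le o(1)+C\overline Z(\tau)^p.
\end{equation}

Suppose that the theorem fails. Then there are $\tau^{(i)}\downarrow0$ such that
$\mathcal M(\lambda\tau^{(i)})\to0$ locally uniformly in $\lambda\ge1$.
By \eqref{eq:Z} and the boundedness of $Z$, the same holds for $Z(\lambda\tau^{(i)})$.
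Hence $\overline Z(\tau^{(i)})\to0$.
Take any $\varepsilon>0$ with $C\varepsilon^p\le\varepsilon/4$.
Take $i$ so large that $\overline Z(\tau^{(i)})<\varepsilon$ and the term $o(1)$ in \eqref{eq:Zbar}
is at most $\varepsilon/4$ on $(0,\tau^{(i)}]$.
If $Z$ reached the value $\varepsilon$ on this interval, then at the largest such $\tau$ we would have
$\overline Z(\tau)\le\varepsilon$, and \eqref{eq:Zbar} would give $Z(\tau)\le\varepsilon/2$.
Therefore $Z(\tau)\to0$. In particular $\|u(t)\|_{L^\infty}^{p-1}=o((T-t)^{-2})$.

Lemma \ref{lem:chain} also holds on a torus, by localization.
Since $|\sin(t|\xi|^2)|\le|t||\xi|^2$, Duhamel's formula gives, for every $\varepsilon>0$ and some $t_1<T$,
\[
\|u(t)\|_{H^s}\le C_\varepsilon+\varepsilon\int_{t_1}^t\frac{\|u(t')\|_{H^s}}{T-t'}\,dt'\qquad(t_1\le t<T).
\]
By Gronwall's inequality, $\|u(t)\|_{L^\infty}\le C\|u(t)\|_{H^s}\le C_\varepsilon(T-t)^{-\varepsilon}$.
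Choosing $\varepsilon<1/(p-1)$, we see that $\|u\|_{L^\infty}^{p-1}\in L^1(0,T)$.
Since $\|f(u)\|_{L^2}\le\|u\|_{L^\infty}^{p-1}\|u\|_{L^2}$, Gronwall's inequality now bounds
$(u,\partial_tu)$ in $H^2\times L^2$ on $[0,T)$. This contradicts the maximality of $T$. \qed

\appendix
\section{Proof of Lemma \ref{lem:exp}}\label{app}
Put $\theta:=n/(\beta-2)$. For $n=1,2,3$ this number equals
\[
\frac{p-1}{p+7},\qquad\frac{p-1}4,\qquad\frac{3(p-1)}{9-p},
\]
respectively. Each term to be estimated is comparable to a power of $R$ whose exponent is continuous in $\delta$.
For $\delta=0$ we have $E=R^n$, $\nu=R^\theta$ and $K\sim R$.
It is therefore enough to obtain strict inequalities between the exponents at $\delta=0$,
and then to take $\delta>0$ small.

In Case A we take $\rho=2$, and we need
\[
\max(n/2,4\theta)<s<\min(2,p).
\]
For $n=1,2,3$, the inequality $4\theta<2$ is equivalent to $p<9$, $p<3$ and $p<15/7$, respectively.
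The inequality $4\theta<p$ is clear for $n\le2$.
For $n=3$ it reads $p^2+3p<12$, which holds for $p<15/7$.
Finally, $n/2<\min(2,p)$ by \eqref{eq:range}. So $s$ exists.

In Case B we need $\rho\in(1,2)$, $s\in(2,p)$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:caseB}
\theta\sigma(\rho)<2\kappa,\qquad \theta\sigma(\rho^*)+(s-2)\kappa<s.
\end{equation}
The condition $n/\rho<2$ is automatic.
Here $\beta\le6$, so $\sigma(2)=3$. Let $\kappa_0:=\theta\sigma(1)/2$.
By letting $\rho\downarrow1$, $s\uparrow p$ and $\kappa\downarrow\kappa_0$, we see that \eqref{eq:caseB} can be satisfied if
\begin{equation}\label{eq:limit}
\kappa_0<1,\qquad 3\theta+(p-2)\kappa_0<p.
\end{equation}
If $n=1$ and $p\ge9$, then $\beta\le4$, so $\sigma(1)=2$ and $\kappa_0=\theta<1$.
The second inequality in \eqref{eq:limit} becomes $(p+1)(p-1)<p(p+7)$, which is true.

If $n=2$ and $3\le p\le4$, then $\beta>4$ and $\kappa_0=4/\beta=2(p-1)/(p+3)<1$.
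The second inequality in \eqref{eq:limit} becomes $7p^2-30p+7<0$.
This convex polynomial equals $-20$ at $p=3$ and $-1$ at $p=4$, so it is negative on $[3,4]$. \qed

\end{document}
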